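# Uniform Manin–Mumford bounds for polynomial automorphisms of the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a polynomial automorphism of $\mathbb C^2$ of dynamical degree $>1$, and let $C$ be an irreducible curve that is not the fixed locus of an involution reversing an iterate of $f$. We prove that the number of periodic points of $f$ on $C$ is bounded in terms of $\deg f$ and $\deg C$ alone. This proves the uniform Manin–Mumford conjecture of Dujardin and Favre in a stronger form. We also bound the number of common periodic points of two such automorphisms in terms of their degrees, and we determine all exceptions. The exceptions disprove another conjecture of Dujardin and Favre. Both bounds extend to points of small height.

## 1. Introduction

An automorphism $f$ of $\mathbb A^2_{\mathbb C}$ is *loxodromic* if $\lim\deg(f^n)^{1/n}>1$. Two automorphisms *have a common iterate* if $f^a=g^b$ for some nonzero integers $a,b$. A *symmetry curve* of $f$ is an irreducible curve that is the fixed locus of a polynomial involution $\iota$ with $\iota f^n\iota=f^{-n}$ for some $n\ge1$. If $f$ has a symmetry curve, then $\operatorname{Jac}f$ is a root of unity and the curve contains infinitely many periodic points [DF, Prop. 7.1].

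### Previous results

Dujardin and Favre [DF] made three conjectures about loxodromic automorphisms.

1. An irreducible curve containing infinitely many periodic points is a symmetry curve.
2. If $|\operatorname{Jac}f|\ne1$, then $\#(C\cap\operatorname{Per}f)$ is bounded in terms of $\deg C$, $\deg f$ and $\operatorname{Jac}f$.
3. If $\operatorname{Per}f\cap\operatorname{Per}g$ is infinite, then $f$ and $g$ have a common iterate.

For $|\operatorname{Jac}f|\neq1$ they proved that $C\cap \operatorname{Per}f$ is finite and that Conjecture 3 holds. Gauthier and Zhang [GZ] recently proved Conjecture 1, together with a Bogomolov-type statement over number fields. Abboud and Zhang [AZ] bounded the number of common periodic points uniformly along one-parameter families, under a hypothesis on the Jacobians. For maps of $\mathbb P^1$ and their products, uniform theorems are due to DeMarco–Krieger–Ye [DKY], Gong–Yap [GY] and Ji–Yap [JY], among others. To my knowledge, Conjectures 2 and 3 have remained open.

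### New results

**Theorem A.** *For all $d,e$ there is $B=B(d,e)$ with the following property. If $f$ is loxodromic of degree $\le d$, and $C\subset \mathbb C^2$ is an irreducible curve of degree $\le e$ that is not a symmetry curve of $f$, then $\#(C\cap\operatorname{Per}f)\le B$.*

This proves Conjecture 2. The bound does not depend on the Jacobian, and no hypothesis on the Jacobian is needed.

Say that a curve $C$ is *shared* by $f$ and $g$ if it is a symmetry curve of $f$ and there is an automorphism $\sigma$, fixing $C$ pointwise, with $\sigma f^a\sigma^{-1}=g^b$ for some $a,b\ge1$. In that case $C\cap\operatorname{Per}f=C\cap\operatorname{Per}g$, and this set is infinite.

**Theorem B.** *For every $d$ there is $B=B(d)$ with the following property. Let $f,g$ be loxodromic of degree $\le d$, without a common iterate. Then $\operatorname{Per}f\cap\operatorname{Per}g$ is contained in the union of at most $B$ points and at most $B$ shared curves. In particular, if there is no shared curve, for instance if $\operatorname{Jac}f$ is not a root of unity, then $\#(\operatorname{Per}f\cap\operatorname{Per}g)\le B$.*

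**Example (Conjecture 3 is false).** Let $f(x,y)=(x^2-y,x)$, $\sigma(x,y)=(x,2y-x)$ and $g=\sigma f\sigma^{-1}$. The involution $(x,y)\mapsto(y,x)$ reverses $f$, and $\sigma$ fixes the diagonal pointwise. So the diagonal is shared, and $f,g$ have infinitely many common periodic points. Positive iterates of $g$ contract the line at infinity to $[1:-1:0]$. Nontrivial iterates of $f$ contract it to $[1:0:0]$ or $[0:1:0]$. Hence there is no common iterate.

Theorem B shows that shared curves are the only obstruction to Conjecture 3.

In the next statement, $\mathcal H_d$ is the space of Hénon maps of degree $\le d$ in normal form, $h(f)$ is the height of the coefficients, and $\hat h_f$ is the canonical height (see §2).

**Theorem C.** *For all $d,e$ there are $B$ and $\varepsilon>0$ such that the following hold for all $f,g\in\mathcal H_d(\overline{\mathbb Q})$.*

1. *An irreducible curve of degree $\le e$ that is not a symmetry curve of $f$ contains at most $B$ algebraic points with $\hat h_f\le\varepsilon(1+h(f))$.*
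2. *If $\operatorname{Per}f\cap\operatorname{Per}g$ is finite, then at most $B$ algebraic points satisfy $\hat h_f+\hat h_g\le\varepsilon(1+h(f)+h(g))$.*

The proofs do not give explicit constants.

### Method

We apply equidistribution on fibre powers of a family, following the strategy of [DGH, Kü, MS, DM, AZ]. The main difficulty is to prove that these fibre powers are non-degenerate over every subvariety of the parameter space.

For this we use the idea of Cantat and Dujardin [CD]. They observed that a holomorphic conjugacy respects the Green functions $G^\pm$. Since $\max(G^+,G^-)=\log^+\|\cdot\|+O(1)$, the conjugacy has polynomial growth, so it is algebraic. In our setting, degeneracy produces a holomorphic deformation that preserves the Green functions. The same growth principle makes this deformation algebraic, and we then show that it is trivial (Lemmas 5.2 and 6.5).

There are two other ingredients. Proposition 4.1 derives a height lower bound from linear independence of Green functions. Theorem 3.1 treats the case of linear dependence. Its proof extends an argument of Gauthier–Zhang [GZ], which rests on an algebraicity criterion of Xie [Xi]. We do not assume the results of [GZ].

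## 2. Preliminaries

### Hénon maps

A *Hénon map* will mean a composition $f=h_{k-1}\circ\dots\circ h_0$, where $h_j(x,y)=(p_j(x)-a_jy,\,x)$, $a_j\ne0$, and $p_j$ is monic and centred of degree $d_j\ge2$. Its degree is $\lambda_f=\prod d_j$. The Hénon maps of degree $\le d$ form a finite union $\mathcal H_d$ of affine varieties over $\mathbb Q$.

Read the indices of $p_j,a_j$ modulo $k$, and define polynomials $x_j$, $j\in\mathbb Z$, by
$$x_{-1}=y,\qquad x_0=x,\qquad x_{j+1}=p_j(x_j)-a_jx_{j-1}.$$
Then $f^n=(x_{nk},x_{nk-1})$. Rescaling the $x_j$ shows that $f^{-1}$ is conjugate to a Hénon map by $(x,y)\mapsto(by,b'x)$, where $b,b'$ are units on a finite étale cover of $\mathcal H_d$. We use this to transfer statements from $f$ to $f^{-1}$.

The group $\operatorname{Aut}(\mathbb A^2)$ acts on its Bass–Serre tree. The vertices are the vector spaces $\langle1,P,Q\rangle$ and $\langle1,Q\rangle$, where $(P,Q)$ is an automorphism, and the edges are the inclusions. The axis of a Hénon map is the path
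$$\dots,\ \langle1,x_j\rangle,\ \langle1,x_j,x_{j+1}\rangle,\ \langle1,x_{j+1}\rangle,\ \dots$$

We use the following known results.

**(F1)** [FM, §2]. A loxodromic $f$ is conjugate to at least one Hénon map, and to only finitely many. The degree of a reduced word is the product of the degrees of its letters. Hence cyclic reduction provides a conjugacy of degree $\le\deg f$, and automorphisms of bounded degree move a given vertex a bounded distance.

**(F2)** [BS, Prop. 4.2]. If $f$ is a Hénon map and $C$ is an algebraic curve, then for large $n$ every branch at infinity of $f^n(C)$ passes through $[1:0:0]$. Consequently $\deg f^n(C)\to\infty$ as $|n|\to\infty$, no curve is periodic, and $\operatorname{Per}f$ is countable.

**(F3)** [La, §4]. Two loxodromic automorphisms whose axes share an end have a common iterate. The centralizer of a loxodromic automorphism is virtually cyclic.

**(F4)** [Br]. A Hénon map preserves no algebraic foliation.

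**(F5)** [GV]. For a non-isotrivial Hénon map over the function field of a complex curve, every point of canonical height zero is periodic.

We also use a consequence of purity of the branch locus and simple connectedness of $\mathbb C^2$.

**(F6)** A finite extension of $\mathbb C(x,y)$ that is unramified along every curve of $\mathbb A^2$ is trivial.

### Green functions and heights

Fix an absolute value. Let $|f|$ be the maximum of $1$, the numbers $|a_j|^{\pm1}$, and the absolute values of the coefficients of the $p_j$. Put $\ell(f)=\log|f|+1$ in the archimedean case and $\ell(f)=\log|f|$ otherwise. Set
$$G^+_{f,n}=\lambda_f^{-n}\log^+|x_{nk}|,\qquad G^-_{f,n}=\lambda_f^{-n}\log^+|x_{-nk-1}|.$$
These converge to the usual Green functions $G_f^\pm$, which satisfy $G_f^\pm\circ f=\lambda_f^{\pm1}G_f^\pm$. We need the following uniform form of the standard estimates.

**Lemma 2.1.** *There is $c=c(d)$ such that, for every $f\in\mathcal H_d$,*
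$$|G_f^\pm(z)-G_{f,n}^\pm(z)|\le c\,2^{-n}\big(\ell(f)+\log^+\|z\|\big),\tag{1}$$
$$\log^+\|z\|\le\max\big(G_f^+(z),G_f^-(z)\big)+c\,\ell(f).\tag{2}$$

*Proof.* Let $R=\exp(c_0\ell(f))$ with $c_0=c_0(d)$ large. If $|x_j|\ge|x_{j-1}|$ and $|x_j|>R$, the leading term of $p_j$ dominates, so
$$|x_{j+1}|\ge|x_j|,\qquad \log|x_{j+1}|=d_j\log|x_j|+O(\ell(f)).\tag{3}$$
Put $R'=R\max(1,\|z\|)$. By induction, $|x_{j-1}|\le\max(R',|x_j|)$ for $j\ge0$. So either (3) applies or $|x_j|,|x_{j-1}|\le R'$. In both cases $\log^+|x_{j+1}|=d_j\log^+|x_j|+O(\log R')$. Summing these estimates gives (1) for $G^+$.

If $|x|\ge|y|$ and $|x|>R$, summing (3) gives $G^+_f=\log|x|+O(\ell(f))$. The same arguments apply to the reversed recurrence. This gives (1) for $G^-$, and (2). ∎

Over $\mathbb C$, (1) shows that $G^\pm$ is continuous and plurisubharmonic in $(f,z)$, and pluriharmonic where it is positive. There $2\partial G^\pm$ is a closed holomorphic 1-form.

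Fix $\overline{\mathbb Q}\subset\mathbb C$. With the usual weights $n_v$, put
$$h(f)=\sum_v n_v\log|f|_v,\qquad \hat h_f=\sum_vn_v(G^+_{f,v}+G^-_{f,v}).$$
The function $\hat h_f$ is the canonical height of [Ka]. It vanishes at periodic points.

We recall the Böttcher function [HO]. In the chart $u=(u_1,u_2)=(1/x,y/x)$ centred at $[1:0:0]$,
$$f(u)=\frac{\big(u_1^{\lambda_f},\,u_1A_2(u)\big)}{1+u_1A_1(u)}\tag{4}$$
with polynomials $A_1,A_2$. The product in
$$\varphi_f=x\prod_{n\ge0}\big(1+(u_1A_1)\circ f^n\big)^{1/\lambda_f^{n+1}}$$
converges near the line $u_1=0$, locally uniformly in $f$. We have $\varphi_f\circ f=\varphi_f^{\lambda_f}$ and $G_f^+=\log|\varphi_f|$. The function $\rho_f=1/\varphi_f=u_1(1+O(u_1))$ is holomorphic near that line. Its Taylor coefficients at $u=0$ are regular functions on $\mathcal H_d$, defined over $\mathbb Q$.

Finally, we record the growth principle in the form we need.

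**Lemma 2.2.** *Let $L\subset\mathbb C^M$ be a closed analytic curve. If $\|z\|\le c(1+|p(z)|)^c$ on $L$ for some polynomial $p$ and some $c>0$, then $L$ is algebraic.*

*Proof.* The map $p:L\to\mathbb C$ is proper, hence a finite branched cover. The elementary symmetric functions of each coordinate on its fibres are entire and of polynomial growth, so they are polynomials. Thus each coordinate is integral over $\mathbb C[p]$ on $L$. So $L$ is a union of components of an algebraic curve. ∎

## 3. Rigidity along a branch at infinity

**Theorem 3.1.** *Let $f,g$ be complex Hénon maps. Let $\Gamma$ be a smooth connected projective curve, and let $\alpha,\beta:\Gamma\dashrightarrow\mathbb A^2$ be rational maps that both have a pole at $o\in\Gamma$. Suppose that $G_g^+\circ\beta$ is an affine function of $G_f^+\circ\alpha$ near $o$. Then there are an automorphism $\sigma$ and integers $a,b\ge1$ with*
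$$\beta=\sigma\circ\alpha,\qquad\sigma f^a\sigma^{-1}=g^b.$$

Gauthier and Zhang treat the pair $(f,f^{-1})$ when two powers of the Böttcher functions are equal. Here the two maps may have unrelated degrees, and the relation may involve an arbitrary constant.

The first lemma is a version of Xie's criterion with a parameter.

**Lemma 3.2.** *Let $0\ne H\in\mathbb C[t][[u_1,\dots,u_N]]$ and $\kappa\in\mathbb N$. There is a nonzero $P\in\mathbb C[t,u]$ with the following property. Suppose that $t_0\in\mathbb C$ and $U\in\mathbb C(\Gamma)^N$ satisfy, for some $A\ge1$,*
$$\operatorname{ord}_oU_i\ge A,\qquad \deg U_i\le\kappa A\quad(1\le i\le N),\qquad H(t_0,U)=0.$$
*Then $P(t_0,U)=0$. If $H$ does not involve $t$, then $P$ can be chosen not to involve $t$.*

*Proof.* Let $\mathfrak m=(u_1,\dots,u_N)$ and $M=(N\kappa+1)D$. The space $\mathbb C(t)[[u]]/(H,\mathfrak m^M)$ has dimension $O(D^{N-1})$ over $\mathbb C(t)$. The polynomials of degree $\le D$ in $u$ form a space of dimension at least $D^N/N!$.

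For large $D$, after clearing denominators, we therefore find $P,Q\in\mathbb C[t,u]$ with $P\neq0$, $\deg_uP\le D$ and $P-QH\in\mathfrak m^M$. The rational function $P(t_0,U)$ vanishes to order at least $MA$ at $o$, and it has at most $DN\kappa A<MA$ poles. So it is zero. For the last assertion, work over $\mathbb C$ instead of $\mathbb C(t)$. ∎

**Lemma 3.3.** *Let $f$ be a Hénon map, $\zeta$ a nonzero tangent vector at a non-periodic point, and $t_0\in\mathbb C^*$. Then $\{(\lambda_f^nt_0,Df^n\zeta):n\in\mathbb Z\}$ is Zariski dense in $\mathbb G_m\times T\mathbb A^2$.*

*Proof.* Suppose that an irreducible $W\subsetneq T\mathbb A^2$ is periodic under $Df$, dominates $\mathbb A^2$, and is not the zero section. Its general fibre is a finite set of nonzero vectors or a curve. The directions of these vectors, or the asymptotic directions of this curve, sweep out a periodic surface in $\mathbb P(T\mathbb A^2)$ that is generically finite over $\mathbb A^2$. The branch curve of each component is periodic, hence empty. By (F6), each component is an algebraic foliation, invariant under an iterate of $f$. This contradicts (F4).

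So no such $W$ exists. Together with (F2), this shows that $T\mathbb A^2$ has no periodic hypersurface and that the orbit of $\zeta$ is dense in $T\mathbb A^2$.

If the lemma fails, the orbit closure therefore has a component that is a periodic hypersurface $\sum_it^iP_i=0$, where the $P_i$ are polynomials on $T\mathbb A^2$. Some iterate multiplies this equation by a constant, so it multiplies each $P_i$ by a constant. Hence each $P_i$ is constant, and the hypersurface is a level set of $t$. Such a level set is not periodic, a contradiction. ∎

*Proof of Theorem 3.1.* We may replace $\alpha,\beta$ by $f^n\alpha,g^n\beta$. By (F2), we can thus assume that both send $o$ to $u=0$. Let $q$ and $q'$ be the orders of $\rho_f\circ\alpha$ and $\rho_g\circ\beta$ at $o$. The hypothesis gives $c\in\mathbb C^*$ with
$$(\rho_g\circ\beta)^{q}=c\,(\rho_f\circ\alpha)^{q'}.\tag{5}$$
By (4), the two $u$-coordinates of $f^n\alpha$ vanish at $o$ to order at least $\lambda_f^{n-1}$. Their degrees are $O(\lambda_f^n)$. The same holds for $g^n\beta$, with $\lambda_g$.

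We will use that each component of the Zariski closure of a union of irreducible curves is the closure of the union of those curves that it contains.

**Step 1: $\log\lambda_f/\log\lambda_g$ is rational.** Let $\mathbb Z^2$ act on $T=\mathbb G_m\times T\mathbb A^2\times T\mathbb A^2$ by
$$(a,b)\cdot(t,\zeta_1,\zeta_2)=(\lambda_f^a\lambda_g^{-b}t,\ Df^a\zeta_1,\ Dg^b\zeta_2).$$
Let $\hat\Gamma\subset T$ be the curve parametrized by $(q/q',\dot\alpha,\dot\beta)$. The dot denotes the derivative with respect to a rational local parameter at $o$. By (5), the translates $(a,b)\cdot\hat\Gamma$ with $a,b\ge0$ satisfy, near $o$,
$$\rho_g\,d\rho_f(\zeta_1)-t\,\rho_f\,d\rho_g(\zeta_2)=0.\tag{6}$$

For $w>0$ put
$$\Sigma_w=\{(a,b):a,b\ge-w,\ |a\log\lambda_f-b\log\lambda_g|\le w\},$$
and let $Z_w$ be the Zariski closure of $\Sigma_w\cdot\hat\Gamma$. Differentiation lowers a positive order by one, and at most doubles a degree up to an additive constant. So Lemma 3.2 applies to (6), in the eight coordinates $(u,\dot u)$, for all but finitely many $(a,b)\in\Sigma_w$. Hence $Z_w\ne T$.

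Choose $w$ so that $\Sigma_w$ is infinite and $\dim Z_w$ is maximal. Let $Z$ be a component of $Z_w$ of top dimension. For $\gamma\in\Sigma_w$, the translate $\gamma Z$ is one of the finitely many components of $Z_{2w}$. So the stabilizer of $Z$ contains infinitely many $(a,b)$ with $|a\log\lambda_f-b\log\lambda_g|\le2w$.

If the ratio of logarithms is irrational, the stabilizer has rank two and contains $n\mathbb Z^2$ for some $n\geq1$. Now $Z$ contains a translate of $\hat\Gamma$. It therefore contains a point $(t,\zeta_1,\zeta_2)$ where $\zeta_1,\zeta_2$ are nonzero vectors at non-periodic points. Lemma 3.3 for $f^n$ gives $Z\supset\mathbb G_m\times T\mathbb A^2\times\{\zeta_2\}$. Lemma 3.3 for $g^n$ then gives $Z=T$, a contradiction.

Replacing $f$ and $g$ by iterates, we now assume $\lambda_f=\lambda_g=\lambda$. Put $F=f\times g$, and let $\Gamma_n\subset\mathbb A^4$ be the curve parametrized by $(f^n\alpha,g^n\beta)$.

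**Step 2: some $\Gamma_{n_0}$ lies in an irreducible $Y\subsetneq\mathbb A^4$ such that $\deg F^n(Y)$ is bounded for $n\ge0$.** Let $Z\subset\mathbb G_m\times\mathbb A^4$ be the Zariski closure of $\bigcup_{n\ge0}\{c^{\lambda^n}\}\times\Gamma_n$. By (5), these curves satisfy $\rho_g^q-t\rho_f^{q'}=0$ near $o$. Lemma 3.2 shows that $Z$ is a proper subset. Applied with $t$ fixed, it also shows that no component of $Z$ has the form $\{t_0\}\times\mathbb A^4$.

The finite map $\Psi(t,z)=(t^\lambda,Fz)$ sends $Z$ into itself. Let $Z_0$ be a component of top dimension. Then every $\Psi^n(Z_0)$ is a component of $Z$.

Choose $n_0$ with $\{c^{\lambda^{n_0}}\}\times\Gamma_{n_0}\subset Z_0$. Let $Y$ be a component containing $\Gamma_{n_0}$ of the corresponding fibre of $Z_0\to\mathbb G_m$. Then $Y\neq\mathbb A^4$. The nonempty fibres of all the maps $\Psi^n(Z_0)\to\mathbb G_m$ have the same pure dimension. So $F^n(Y)$ is a component of one of these fibres, and Bézout's theorem bounds its degree.

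**Step 3: $Y$ is the graph of a conjugacy.** Write $(z,z')$ for the points of $\mathbb A^2\times\mathbb A^2$. Neither projection of $Y$ is constant. By (F2) and the degree bound, both are dominant.

Suppose that $Y$ is a hypersurface, with irreducible equation $\sum P_i(z)Q_i(z')=0$ and the $Q_i$ linearly independent. Some $P_i$ is nonconstant, and $\deg F^n(Y)\ge\deg(P_i\circ f^{-n})\to\infty$. This is impossible, so $Y$ is a surface.

Let $\hat Y\to\mathbb A^2$ be the normalization of the first factor in $\mathbb C(Y)$. Let $E(Y)\subset\mathbb A^2$ be the union of its branch curve and the images of the polar curves of $z'$ on $\hat Y$.

A general linear form in $z'$ generates $\mathbb C(Y)$ over $\mathbb C(z)$ and has the same polar curves as $z'$. Its irreducible equation over $\mathbb C[z]$ has total degree at most $\deg Y$. The product of the leading coefficient and the discriminant of this equation vanishes on $E(Y)$. Thus $\deg E(Y)$ is bounded in terms of $\deg Y$.

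Since $E(F^nY)=f^n(E(Y))$, (F2) forces $E(Y)=\emptyset$. By (F6), $\hat Y=\mathbb A^2$, and $z'=\sigma_0(z)$ is polynomial. By symmetry, $\sigma_0$ is an automorphism.

The automorphisms $g^n\sigma_0f^{-n}$ have graphs $F^n(Y)$, so their degrees are bounded for $n\ge0$. By (F1), the axes of $\sigma_0f\sigma_0^{-1}$ and $g$ have the same repelling end. By (F3), $\sigma_0f^a\sigma_0^{-1}=g^b$ with $a,b\ge1$. Take $\sigma=g^{-n_0}\sigma_0f^{n_0}$. ∎

**Corollary 3.4.** *If $G_f^-$ is an affine function of $G_f^+$ along one branch at infinity of an irreducible curve $C$, then $C$ is a symmetry curve of $f$.*

*Proof.* Apply Theorem 3.1 to $f$ and the normal form of $f^{-1}$. We obtain $\iota$ fixing $C$ pointwise with $\iota f^a\iota^{-1}=f^{-b}$. Comparing dynamical degrees gives $a=b$. Then $\iota^2$ commutes with $f^a$, so it fixes every curve $f^{an}(C)$ pointwise. By (F2), $\iota^2=\mathrm{id}$. Clearly $\iota\ne\mathrm{id}$. Plane automorphisms of finite order are conjugate to linear maps, so the fixed locus of $\iota$ is irreducible and equals $C$. ∎

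## 4. A lower bound for heights

Let $f_1,\dots,f_r$ be complex Hénon maps. Call $(z_1,\dots,z_r)\in(\mathbb C^2)^r$ *$\varepsilon$-small* if either

- each $z_i$ is $f_i$-periodic, or
- all $f_i$ and $z_i$ are defined over $\overline{\mathbb Q}$, and $\sum\hat h_{f_i}(z_i)\le\varepsilon\big(1+\sum h(f_i)\big)$.

We use the following results of Yuan and Zhang [YZ, §§5.3–5.4].

**(YZ)** Let $X$ be a smooth quasi-projective variety of dimension $n$ over a number field. Let $\overline L$ be a limit, in the boundary topology, of nef hermitian $\mathbb Q$-line bundles on projective models of $X$. Suppose that the measure $c_1(\overline L)_v^n$ is nonzero at an archimedean place $v$. Then:

- **(a)** For any Weil height $h$ on $X$, there are $\varepsilon,c>0$ with $h_{\overline L}\ge\varepsilon h-c$ on a dense Zariski open set.
- **(b)** The Galois orbits of any generic sequence with $h_{\overline L}\to0$ equidistribute at $v$ to the probability measure proportional to $c_1(\overline L)^n_v$.

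Indeed, the mass of the measure is the geometric degree of $\overline L$, which is therefore positive. Statement (a) is then their height inequality. Statement (b) is their equidistribution theorem, since their fundamental inequality gives $\overline L^{n+1}=0$ when such a sequence exists.

**Proposition 4.1.** *Let $X$ be an irreducible variety of dimension $n\geq1$ over $\overline{\mathbb Q}$, with morphisms $(f_i,z_i):X\to\mathcal H_d\times\mathbb A^2$ for $1\le i\le r$. Let $G_1,\dots,G_{2r}$ be the functions $G^\pm_{f_i}(z_i)$. Suppose that they are all positive on a connected open set $\Omega\subset X_{\rm reg}(\mathbb C)$, and that*

1. *the forms $\partial G_j$ span the cotangent space at some point of $\Omega$;*
2. *the functions $G_j|_\Omega$ span a real vector space of dimension $>n$.*

*Then there are $\varepsilon>0$ and a dense Zariski open set $X^0\subset X$, defined over $\overline{\mathbb Q}$, such that $(z_1,\dots,z_r)$ is $\varepsilon$-small at no point of $X^0(\mathbb C)$.*

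*Proof.* By analyticity, both hypotheses survive shrinking $\Omega$. So we may assume that $X$ is smooth and affine, and that $G=(G_j)_j=\operatorname{Re}w$ on $\Omega$ for a holomorphic immersion $w:\Omega\to\mathbb C^{2r}$. Let $T_p$ be the image of $dw_p$.

*The Euclidean norm $|G|$ is strictly plurisubharmonic somewhere in $\Omega$.* Its Levi form at $p$ vanishes on a vector $\xi$ exactly when $dw_p(\xi)\in\mathbb C\,G(p)$. So if the assertion fails, $w+\bar w$ is a smooth section of the holomorphic subbundle $(T_p)_p$. Applying $\bar\partial$ gives $\overline{T_p}=T_p$. The map $p\mapsto T_p$ to the Grassmannian is then both holomorphic and antiholomorphic, hence constant. So $G$ takes values in a real subspace of dimension $n$, contrary to hypothesis 2.

On $\mathbb R_{\ge0}^{2r}$, the Euclidean norm is a locally uniform limit of functions $\Phi$ that are maxima of finitely many linear forms with positive rational coefficients. The Monge–Ampère operator is continuous under locally uniform convergence. We can therefore fix such a $\Phi$ with
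$$\int_\Omega(dd^c\Phi(G))^n>0.\tag{7}$$

*An adelic line bundle.* Embed $X$ as a closed subvariety of $\mathbb A^M$ over a number field $K\subset\mathbb C$. Choose the coordinates to include those of the $z_i$, the coefficients of the $f_i$, and the inverses of their $a_j$. Take the closure of $X$ in $\mathbb A^M_{\mathcal O_K}$ as a model.

In $\Phi(G)$, replace each $G^\pm_{f_i}$ by its approximation $G^\pm_{f_i,m}$. At every place, the result has the form
$$N^{-1}\log\max(1,|P_1|,\dots,|P_l|),$$
where $N\in\mathbb N$ and the regular functions $P_1,\dots,P_l$ on the model are independent of the place. This is the Green function of $N^{-1}$ times the pullback of the hyperplane at infinity of $\mathbb P^l$ with its standard metric. That pullback is nef.

By (1), these divisors converge in the boundary topology as $m\to\infty$. Their limit $\overline L$ has Green function $\Phi(G_v)\ge0$ at each place $v$. Hence $h_{\overline L}\le c_1\sum\hat h_{f_i}(z_i)$ for a constant $c_1$. By (7), (YZ) applies at the place given by $K\subset\mathbb C$.

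*Conclusion.* Suppose that a generic sequence has $h_{\overline L}\to0$. All local terms are nonnegative, so the averages of $\Phi(G)$ over its Galois orbits in $X(\mathbb C)$ tend to $0$. By (b), the measure $(dd^c\Phi(G))^n$ is carried by $\{\Phi(G)=0\}$. This contradicts (7).

So $h_{\overline L}$ has a positive lower bound on a dense Zariski open set. Combining this with (a), we find $\varepsilon>0$ and $X^0$ such that
$$\sum\hat h_{f_i}(z_i)>\varepsilon\Big(1+\sum h(f_i)\Big)\quad\text{on }X^0(\overline{\mathbb Q}).$$

Finally, every $\varepsilon$-small point of $X(\mathbb C)$ lies on a $\overline{\mathbb Q}$-subvariety consisting of $\varepsilon$-small points. This subvariety is defined by periodicity equations, or by fixing the algebraic values of the $f_i$ and $z_i$. It has no algebraic point in $X^0$, so it does not meet $X^0$. ∎

We turn this into a bound on fibres by a standard counting argument.

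**Corollary 4.2.** *Let $S$ be an irreducible affine variety over $\overline{\mathbb Q}$ with morphisms $f_1,\dots,f_r:S\to\mathcal H_d$. Let $V\subset S\times(\mathbb A^2)^r$ be a closed subvariety, flat over $S$, with geometrically integral fibres. Suppose that, for some $m$, the hypotheses of Proposition 4.1 hold on a birational model of the fibre power $V^m_S$, with its $rm$ maps to $\mathcal H_d\times\mathbb A^2$.*

*Then there are $D$, $\varepsilon>0$ and a dense open set $S^0\subset S$ with the following property. For every $s\in S^0(\mathbb C)$, some polynomial of degree $\le D$ vanishes at all $\varepsilon$-small points of $V_s$ but not identically on $V_s$.*

*Proof.* An $m$-tuple of $\varepsilon$-small points is $m\varepsilon$-small. So for small $\varepsilon$, Proposition 4.1 gives a polynomial $P(s,v_1,\dots,v_m)$ that is nonzero on $V_S^m$ and vanishes on all such tuples. For $s$ in a dense open set, $P(s,\cdot)$ is nonzero on $V_s^m$.

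Fix such an $s$. Take $i$ maximal such that $P(s,v_1,\dots,v_i,\cdot)$ is nonzero on $V_s^{m-i}$ for some $\varepsilon$-small points $v_1,\dots,v_i$. Then $0\le i<m$. Fix $v_{i+2},\dots,v_m\in V_s$ so that the resulting polynomial in $v_{i+1}$ is nonzero on $V_s$. By maximality of $i$, it vanishes at every $\varepsilon$-small point. ∎

## 5. Curves

Let $r\in\{1,2\}$. A *configuration* consists of $f_1,\dots,f_r\in\mathcal H_d(\mathbb C)$ and an irreducible curve $C\subset(\mathbb A^2)^r$ of degree $\le e$ whose projections $z_i:C\to\mathbb A^2$ are closed embeddings. It is *special* if both of the following hold:

- $z_1(C)$ is a symmetry curve of $f_1$;
- when $r=2$, we have $z_2=\sigma\circ z_1$ for an automorphism $\sigma$ with $\sigma f_1^a\sigma^{-1}=f_2^b$ for some $a,b\ge1$.

**Proposition 5.1.** *There are $B$ and $\varepsilon>0$, depending only on $d,e$, such that the curve of every non-special configuration contains at most $B$ points that are $\varepsilon$-small.*

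*Proof.* By the theory of Chow varieties, configurations form a constructible set defined over $\overline{\mathbb Q}$. By Noetherian induction, it suffices to prove the statement on a dense open subset of each irreducible locally closed $\overline{\mathbb Q}$-subvariety $S$ of this set. We may replace $S$ by any variety that is quasi-finite and dominant over it. Each configuration then occurs for only finitely many $s\in S$.

We may thus assume that $S$ is smooth and affine, that the family of curves $C_s$ is flat, and that their smooth projective models form a smooth family over $S$. We may also assume that this family has a section $o$ at infinity, with a rational function $\tau$ that is a local parameter at $o(s)$ on each fibre. Let $\mathcal C\to S$ be the family of normalizations of the affine curves $C_s$. After shrinking $S$, the map $\mathcal C\to S\times(\mathbb A^2)^r$ is finite.

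Let $G_1,\dots,G_{2r}$ be the functions $G_{f_i}^\pm(z_i)$ on $\mathcal C$. Every $z_i$ has a pole along $o$. Apply (F2) at the generic point of $S$, and compose suitable iterates with the Böttcher functions. After shrinking $S$ and passing to a finite cover, we get positive integers $N_j,q_j$ with
$$N_jG_j=\log|\varphi_j|,\qquad\varphi_j=\sum_{l\ge-q_j}c_{jl}(s)\,\tau^l,\qquad c_{jl}\in\mathcal O(S).$$
The leading coefficients are units. The series converge for small $\tau\neq0$, locally uniformly in $s$. After another finite cover, we can take $\varphi_1^{-1/q_1}$ as a new analytic local parameter. The coefficients remain in $\mathcal O(S)$, and now $\varphi_1=\tau^{-q_1}$.

**Case 1: every $\varphi_j$ is a monomial in $\tau$.** On each fibre, the $G_j$ are affine functions of one another near $o(s)$. By Theorem 3.1 and Corollary 3.4, all configurations in $S$ are special. There is nothing to prove.

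**Case 2: some $\varphi_j$, say $\varphi_2$, is not a monomial.** Shrink $S$ so that one of its non-leading coefficients vanishes nowhere. Then $G_1,G_2$ are linearly independent modulo constants near $o(s)$, on every fibre.

**Lemma 5.2.** *In Case 2, the $c_{jl}$ generate a field of transcendence degree $\dim S$.*

*Proof.* Otherwise there is a smooth irreducible affine complex curve $\Delta\subset S_{\mathbb C}$ on which all the $c_{jl}$ are constant. Let $Y=\mathcal C|_\Delta$, a smooth surface. Choose a small disc $\Delta'\subset\Delta$ and a small $\delta>0$. In the coordinates $(s,\tau)$ on $\Delta'\times\{0<|\tau|<\delta\}$, all the $G_j$ are positive and depend only on $\tau$. Moreover
$$\partial G_2=R(\tau)\,\partial G_1$$
with $R$ holomorphic and nonconstant.

Let $W$ be the connected component of $\{G_1>0,\dots,G_{2r}>0\}\subset Y$ containing this region. Fix $\tau_0$ with $0<|\tau_0|<\delta$. The holomorphic 1-form $\partial G_2-R(\tau_0)\partial G_1$ is not identically zero on $W$, and it vanishes at every point of the disc $\Delta'\times\{\tau_0\}$. Let $L$ be the irreducible component of its zero set containing this disc. It is a closed analytic curve in $W$.

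Each $G_j$ is harmonic on $L$ and constant on the disc, so it is a positive constant on $L$. Hence $L$ cannot accumulate on $\partial W$, and $L$ is closed in $Y$. Its image $L'\subset\Delta\times(\mathbb A^2)^r$ is a closed analytic curve. By (2),
$$\log^+\|z_i\|\le c\log|f_i|+O(1)\quad\text{on }L'.$$
Apply Lemma 2.2, taking for $p$ a finite map $\Delta\to\mathbb A^1$. It shows that $L'$ is algebraic.

Now view $f_i$ and $z_i$ over the function field of $L'$. For each $n\in\mathbb Z$, the Green functions of $f_i^n(z_i)$ are constant on $L'$. By (2), the pole orders of $f_i^n(z_i)$ are bounded independently of $n$. So $z_i$ has canonical height zero. It is not periodic, because its Green functions are positive. By (F5), $f_i$ is isotrivial. By the finiteness in (F1), it is constant on $\Delta$. Then (2) shows that $z_i$ is bounded on $L'$, hence constant.

Thus the point of $C_s$ with parameter $\tau_0$ is independent of $s\in\Delta'$. This holds for every small $\tau_0$, so $C_s$ is independent of $s\in \Delta'$. The maps $f_i$ are constant as well. So one configuration occurs for infinitely many $s$, a contradiction. ∎

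We finish Case 2. By Lemma 5.2, the forms $dc_{jl}$ span $T^*_{s_0}S$ at some point $s_0$. Hence so do the covectors $d_s\varphi_j(s_0,\tau)$, as $j$ and the small parameter $\tau\ne0$ vary. Put $m=\dim S+1$, and choose small nonzero $\tau_1,\dots,\tau_m$ such that the $d_s\varphi_j(s_0,\tau_i)$ already span.

Consider the point $(s_0,\tau_1,\dots,\tau_m)$ of $\mathcal C^m_S$. The forms $\partial G_1$ on the $m$ factors are nonzero multiples of the $d\tau_i$. Together with the remaining forms $\partial G_j$, they span the cotangent space. The functions $G_1,G_2$ on the $m$ factors give $2m$ linearly independent functions, and
$$2m>m+\dim S=\dim\mathcal C^m_S.$$
So Corollary 4.2 applies. By Bézout's theorem, $C_s$ contains at most $De$ points that are $\varepsilon$-small, for all $s$ in a dense open subset of $S$. This proves Proposition 5.1. ∎

## 6. Two automorphisms of the plane

Consider triples $(f,g_0,\psi)$ with $f,g_0\in\mathcal H_d(\mathbb C)$ and $\psi$ an automorphism of degree $\le e$. Put $g=\psi^{-1}g_0\psi$ and $G_g^\pm=G_{g_0}^\pm\circ\psi$.

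**Proposition 6.1.** *There are $D$ and $\varepsilon>0$, depending only on $d,e$, with the following property. If $f$ and $g$ have no common iterate, then the points $z$ such that $(z,\psi(z))$ is $\varepsilon$-small for $(f,g_0)$ lie on a curve of degree $\le D$.*

Write $U_f=\{G_f^+>0,\ G_f^->0\}\subset\mathbb C^2$, and define $U_g$ in the same way.

**Lemma 6.2.** *The form $\partial G_f^+\wedge\partial G_f^-$ is nonzero on a dense open subset of $U_f$. The same holds for $g$.*

*Proof.* Otherwise it vanishes on a component $W$ of $U_f$. A nonempty level set $E$ of $(G_f^+,G_f^-)$ in $W$ is compact, by (2). Locally $G_f^\pm=\operatorname{Re}w^\pm$, and the holomorphic map $(w^+,w^-)$ has rank $\le1$. So every point of $E$ lies on a germ of complex curve contained in $E$. This is impossible at a point of $E$ where the Euclidean norm is maximal. ∎

**Lemma 6.3.** *If $f$ and $g$ have no common iterate, then each of the four sets $\{G_f^\pm\le1\}\cap\{G_g^\pm\le1\}$ is bounded.*

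*Proof.* Suppose that $z_n\to\infty$ in one of these sets. We take limits along a non-principal ultrafilter. Orient the edge $\langle1,Q\rangle\subset\langle1,P,Q\rangle$ of the tree towards $\langle1,Q\rangle$ if $Q(z_n)=o(P(z_n))$. Orient it the other way if $P(z_n)=O(Q(z_n))$. This is well defined because $(P,Q)(z_n)\to\infty$.

Each vertex has at most one outgoing edge. At $\langle1,P,Q\rangle$, two independent linear forms in $P,Q$ cannot both be $o(\|(P,Q)\|)$. The neighbours of $\langle1,Q\rangle$ are the spaces $\langle1,P+p(Q),Q\rangle$ with $p$ a polynomial. If $P=O(Q)$ and $P+p(Q)=O(Q)$, then $Q\to\infty$ and $\deg p\le1$, so the two neighbours coincide.

It follows that all rays oriented towards infinity define the same end. Otherwise the geodesic joining two such ends would contain a vertex with two outgoing edges.

If $G_f^+(z_n)$ is bounded, then $x_{j+1}(z_n)=o(x_j(z_n))$ for every $j$. Indeed, otherwise $x_j=O(x_{j+1})$, so $|x_{j+2}|\ge|x_{j+1}|\to\infty$, and (3) gives $G_f^+(z_n)\to\infty$. Thus all edges of the axis of $f$ point in one direction. The same conclusion holds if $G_f^-(z_n)$ is bounded, and it holds for $g$ as well. So the two axes share an end, contrary to (F3). ∎

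**Lemma 6.4.** *If $f$ and $g$ have no common iterate, then $G_f^+,G_g^+,G_g^-$ are linearly independent modulo constants on some component $\Omega_0$ of $U_f\cap U_g$.*

*Proof.* By Lemma 6.3 and (2), we can choose a line $\Lambda=\{y=y_0\}$ such that $G_f^-$ and $G_g^\pm$ are positive on $\Lambda\cap\{G_f^+\le1\}$. On $\Lambda$, the function $G_f^+$ tends to infinity and is harmonic where positive, so it has a zero.

Take a regular value $c\in(0,1)$ of this function and a component $\Delta$ of $\Lambda\cap\{G_f^+<c\}$. By the maximum principle, $\partial\Delta$ is a single Jordan curve. Let $\Omega_0$ be the component of $U_f\cap U_g$ containing it.

Suppose that $aG_f^+=bG_g^++b'G_g^-+b''$ on $\Omega_0$. The right side is harmonic near $\overline\Delta$ and constant on $\partial\Delta$, so it is constant on $\overline\Delta$. Since $G_f^+<c$ in $\Delta$, we get $a=0$. Lemma 6.2 then gives $b=b'=0$. ∎

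*Proof of Proposition 6.1.* The triples form a constructible set over $\overline{\mathbb Q}$. By Noetherian induction, it suffices to treat a dense open subset of each smooth irreducible affine $\overline{\mathbb Q}$-subvariety $S$ of this set. Let $s_0\in S(\mathbb C)$ lie over the generic point, and write $f=f_{s_0}$, $g=g_{s_0}$. If $f^a=g^b$, this identity holds on all of $S$ and there is nothing to prove. So assume that $f,g$ have no common iterate.

Let $\mathrm{Aff}$ be the affine group of the plane. Consider the morphism
$$\Theta(A,s)=(Af_sA^{-1},\,Ag_sA^{-1})$$
from $\mathrm{Aff}\times S$ to the space of pairs of polynomial maps of bounded degree. By (F1) and (F3), a value of $\Theta$ leaves only countably many possibilities successively for $f_s$, $A$, $g_{0,s}$ and $\psi_s$. So $\Theta$ is quasi-finite, hence generically an immersion. Since it is equivariant under $\mathrm{Aff}$, it is an immersion at $(\mathrm{id},s_0)$.

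Let $\omega_f^\pm,\omega_g^\pm$ denote the forms $2\partial G_f^\pm,2\partial G_g^\pm$ in the variables $(s,z)\in S\times\mathbb C^2$. Let $U'$ be the set of $z\in U_f\cap U_g$ where $\omega_f^+,\omega_f^-$ are independent on the fibre $\{s_0\}\times\mathbb C^2$. It is dense in $U_f\cap U_g$ by Lemma 6.2. For $z\in U'$, let $N_z\subset T_{s_0}S$ be the projection of the common kernel of the four forms at $(s_0,z)$.

**Lemma 6.5.** $\bigcap_{z\in U'}N_z=0$.

*Proof.* Let $\xi$ lie in the intersection. By Lemma 6.2, the equations $\omega_f^\pm(\xi,\eta_f)=0$ define a meromorphic vector field $\eta_f$ on $U_f$. Define $\eta_g$ on $U_g$ in the same way. By the choice of $\xi$, the two fields agree on $U_f\cap U_g$.

By Lemma 6.3, $U_f\cup U_g$ contains the exterior of a ball. By the Hartogs–Levi extension theorem, there is a meromorphic vector field $\eta$ on $\mathbb C^2$ that agrees with $\eta_f$ and $\eta_g$ outside this ball.

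Let $\dot f,\dot g$ be the derivatives of $f_s,g_s$ along $\xi$. The map $(s,z)\mapsto(s,f_s(z))$ multiplies $\omega_f^\pm$ by constants, so it preserves their common kernel. The same holds for $g$. Hence
$$\dot f=\eta\circ f-Df\cdot\eta,\qquad\dot g=\eta\circ g-Dg\cdot\eta.\tag{8}$$
Each identity holds first on a nonempty open set, and then everywhere by analytic continuation. Thus $\eta$ is an infinitesimal conjugacy. We now show that it is affine.

Consider the truncated cone $\mathcal K=\{|x|>R,\ \tfrac12<|y/x|<2\}$ with $R$ large. On $\mathcal K$, the Böttcher expansions give, for any vector $v=(v_1,v_2)$,
$$\omega_f^+(\xi,v)=\frac{v_1}x+O\Big(\frac{\|v\|}{\|z\|^2}+\|\xi\|\Big),\qquad\omega_f^-(\xi,v)=\frac{v_2}y+O\Big(\frac{\|v\|}{\|z\|^2}+\|\xi\|\Big).$$
So $\eta$ is holomorphic and $O(\|z\|)$ on $\mathcal K$.

Outside $\mathcal K$ we have $\|z\|=O(1+|x-y|)$. By Lemma 2.2, the polar curve of $\eta$ is algebraic. It is $f$-invariant by (8), so it is empty by (F2). Hence $\eta$ is entire. It grows at most linearly on an open set of lines through the origin, so its homogeneous terms of degree $\ge2$ vanish.

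Thus $\eta$ lies in the Lie algebra of $\mathrm{Aff}$, and (8) says that $d\Theta(-\eta,\xi)=0$ at $(\mathrm{id},s_0)$. Therefore $\xi=0$. ∎

Choose $z_1,\dots,z_{m_1}\in U'$ with $\bigcap_i N_{z_i}=0$. Add $m_2=\dim S+1$ further points of $U'\cap\Omega_0$, and put $m=m_1+m_2$.

Consider the point $(s_0,z_1,\dots,z_m)$ of $X=S\times(\mathbb A^2)^m$. A tangent vector annihilated by all $4m$ forms has zero component along $S$. Its other components then vanish, because each $z_i$ lies in $U'$. So the forms span the cotangent space.

By the definition of $U'$ and Lemma 6.4, the $4m$ Green functions span, near this point, a real vector space of dimension at least
$$2m_1+3m_2=\dim X+1.$$
Apply Corollary 4.2 to the family of graphs of the $\psi_s$, and pull back the resulting polynomial by $z\mapsto(z,\psi_s(z))$. This gives a curve of bounded degree for all $s$ in a dense open subset of $S$, and proves Proposition 6.1. ∎

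## 7. Proofs of the main theorems

**Theorem A.** By (F1), an automorphism of degree $\le d$ conjugates $f$ to an element of $\mathcal H_d$. It sends $C$ to a curve of degree $\le de$, which is not a symmetry curve of the conjugated map. Apply Proposition 5.1 with $r=1$. ∎

**Theorem B.** A plane automorphism and its inverse have the same degree. So by (F1), after a simultaneous conjugation, we may assume that $f\in\mathcal H_d$ and $g=\psi^{-1}g_0\psi$, with $g_0\in\mathcal H_d$ and $\deg\psi\le d^2$. By Proposition 6.1, the common periodic points lie on a curve of degree bounded in terms of $d$.

Each irreducible component $C$ of this curve gives a configuration
$$\big(f,\ g_0;\ \{(z,\psi(z)):z\in C\}\big)$$
of bounded degree. If it is not special, Proposition 5.1 bounds the number of common periodic points on $C$. If it is special, with conjugacy $\sigma$, then $C$ is a symmetry curve of $f$. Moreover $\psi^{-1}\sigma$ fixes $C$ pointwise and conjugates $f^a$ to $g^b$. So $C$ is shared. ∎

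**Theorem C.** Part 1 is Proposition 5.1 with $r=1$. In part 2, finiteness of $\operatorname{Per}f\cap\operatorname{Per}g$ excludes both a common iterate and a shared curve. Repeat the proof of Theorem B with $\psi=\mathrm{id}$, using $\varepsilon$-small points in place of periodic points. ∎
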